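# Slow meromorphic solutions force integrability: the Ablowitz–Halburd–Herbst criterion for all birational systems of second order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ablowitz, Halburd and Herbst proposed that a difference equation with sufficiently many finite-order meromorphic solutions is integrable. We prove this for every birational system of second order, autonomous or not. If the admissible solutions of subexponential growth are Zariski dense, then the system has zero algebraic entropy and is either linearizable or a discrete Painlevé equation in Sakai's sense. For rational systems of any order, we bound the growth of solutions from below in terms of dynamical degrees, and the bound is sharp.

## 1. The problem and the results

Let $\mathcal M$ be the field of meromorphic functions on $\mathbb C$, and put $\sigma g(z)=g(z+1)$. Fix a coefficient field $\mathbb K$ with $\mathbb C\subset\mathbb K\subset\mathcal M$ and $\sigma\mathbb K=\mathbb K$, for example $\mathbb C(z)$. We study systems

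$$\sigma f=\Phi(f),\qquad f=(f_1,\dots,f_q),\tag{1}$$

where $\Phi$ is a dominant rational self-map of affine $q$-space over $\mathbb K$. A scalar equation $w(z+1)=R(z,w(z),w(z-1))$ is a system with $q=2$. It is birational when $R$ is a Möbius function of $w(z-1)$.

Ablowitz, Halburd and Herbst [AHH] proposed in 2000 that the existence of sufficiently many finite-order meromorphic solutions is the difference analogue of the Painlevé property. The problem is to prove that this analytic condition forces integrability.

### Previous results

Yanagihara [Y] treated first-order equations. In second order, [AHH] obtained degree bounds for special families.

Halburd and Korhonen [HK2] classified the family $w(z+1)+w(z-1)=R(z,w(z))$. One admissible finite-order solution that satisfies no Riccati equation reduces it to an explicit list of linearizable and Painlevé equations. Ronkainen [R] and Wen [W] studied families containing other discrete Painlevé equations. The underlying estimates were extended to hyper-order less than one in [HKT], and to $\log T(r)=o(r)$ in [ZK]. In [HK3], Nevanlinna growth and degree growth are shown, by separate calculations, to impose parallel conditions on one family.

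These classifications use singularity calculations specific to each family. I know of no earlier theorem for general second-order birational systems, or of one that bounds Nevanlinna growth by algebraic entropy.

On the algebraic side, Gizatullin [G] and Diller–Favre [DF] classified autonomous maps of zero entropy. Mase [M] proved that a nonautonomous map with zero entropy and unbounded degrees belongs to Sakai's class [S], assuming that it has a space of initial conditions.

### Definitions

A *solution* is a nonconstant $f\in\mathcal M^q$ at which $\Phi$ is defined and (1) holds. Let $T_f(r)$ be the characteristic of $(1:f_1:\dots:f_q)$. Write $S(r)$ for any quantity that is $o(T_f(r))$ outside a set of finite logarithmic measure.

The solution is *admissible* if $T(r,a)=S(r)$ for every $a\in\mathbb K$. For $\mathbb K=\mathbb C(z)$, this means that $f$ is not rational. Put

$$\gamma(f)=\liminf_{r\to\infty}\frac{\log T_f(r)}{r}.$$

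Call $f$ *slow* if it is admissible and $\gamma(f)=0$. Admissible solutions of finite order, or of hyper-order less than one, are slow.

A set of solutions is *dense* if no nonzero polynomial over $\mathbb K$ vanishes on all of them. This is our meaning of "sufficiently many". For a scalar second-order equation, it says only that the solutions do not all satisfy one common first-order algebraic difference equation. A single solution forms a dense set if it is *nondegenerate*, that is, if its components are algebraically independent over $\mathbb K$.

Extend $\sigma$ to $L=\mathbb K(x_1,\dots,x_q)$ by $\sigma x=\Phi(x)$. Write $\sigma^nx=\Phi_n(x)$, and let $d_n$ be the degree of $\Phi_n$ on $\mathbb P^q$. The *algebraic entropy* is $\lim n^{-1}\log d_n$. Let $k$ be an algebraic closure of $\mathbb K$, and fix an extension of $\sigma$ to $k$.

### New results

**Theorem 1.** Let $q=2$ and let $\Phi$ be birational. Suppose that the slow solutions are dense. Then

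$$d_n\le 1+(d_1-1)n^2\qquad(n\ge1).\tag{2}$$

Moreover, exactly one of the following holds.

**(L) The system is linearizable.** There are $u,v$ with $k(u,v)=k(x_1,x_2)$, and $m\ge1$, such that $\sigma^m$ either acts on $(1:u:v)$ by a matrix in $GL_3(k)$, or has the Riccati cascade form
$$\sigma^mu=\frac{au+b}{cu+d},\qquad \sigma^mv=\frac{Av+B}{Cv+D},$$
with $a,b,c,d\in k$ and $A,B,C,D\in k(u)$. Here $d_n=O(n)$.

**(P) The system is of Painlevé type.** After a birational change of variables over $k$, it is an isomorphism from a generalized Halphen surface $X$ to its shift $X^\sigma$, acting with infinite order on $\operatorname{Pic}X$. Here $d_n\asymp n^2$.

A generalized Halphen surface is a smooth projective rational surface with an effective anticanonical divisor whose components are all orthogonal to $K_X$. Thus (P) is the geometric definition of a discrete Painlevé equation [S, M], with the autonomous versions included. In particular, the space of initial conditions is a conclusion here.

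For general $q$, let $D_i(n)=(\Phi_n^*H)^i\cdot H^{q-i}$, computed on a resolution, where $H$ is the hyperplane class. The dynamical degrees are $\lambda_i=\lim D_i(n)^{1/n}$. Put

$$\rho=\frac{\max_{0\le i\le q}\lambda_i^2}{\max_{0\le i<q}\lambda_i\lambda_{i+1}}.$$

**Theorem 2.** Let $\Phi$ be dominant and $q$ arbitrary. For every $\gamma_0<\log\rho$, there is a nonzero polynomial over $\mathbb K$ that vanishes on all admissible solutions with $\gamma(f)\le\gamma_0$.

Hence $\gamma(f)\ge\log\rho$ for every admissible nondegenerate solution. For birational systems with $q=2$, this reads
$$\liminf_{r\to\infty}\frac{\log T_f(r)}r\ \ge\ \text{algebraic entropy}.$$

**Theorem 3.** In case (P), let $f$ be a slow nondegenerate solution. Then the Nevanlinna deficiencies $\delta(a,f_1)$ and $\delta(a,f_2)$ vanish for all $a\in\mathbb K\cup\{\infty\}$. In particular, a birational second-order system is linearizable if it has a slow nondegenerate solution with an entire component.

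Section 7 gives an arithmetic version of Theorem 1.

### Sharpness and scope

* Both cases occur. Linear systems with constant coefficients give (L). Generic QRT maps, with their elliptic-function solutions, give (P).
* Density cannot be dropped. The birational map $(x,y)\mapsto(2x+y,\ y(2x+y))$ has $d_n=2^n$ and the slow solution $(2^z,0)$.
* Theorem 2 is sharp, and exponential growth cannot be allowed in Theorem 1. Let $\lambda>1$ satisfy $\lambda+\lambda^{-1}=3$. The equation $w(z+1)w(z-1)=w(z)^3$ has entropy $\log\lambda$. Its solution $w=\exp(\lambda^z)$ is nondegenerate over $\mathbb C$ and has characteristic $O(\lambda^r)$.

We do not address the converse problem of constructing finite-order solutions of every discrete Painlevé equation. For noninvertible second-order systems with dense slow solutions, Theorem 2 gives $\lambda_1=\lambda_2$, but we do not classify these systems.

### Method

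The key idea comes from Halburd and Korhonen [HK1], and was found independently by Chiang and Feng [CF]. By the Poisson–Jensen formula, a shift is negligible compared with the characteristic of a slowly growing function. We apply this to all rational functions of a solution at once. The result is a positive shift-invariant functional on the divisor classes of all blow-ups of the phase space.

The functional is analogous to the class of an Ahlfors current [Mc]. The space of classes is Manin's, as used in [BFJ, C]. The treatment of subspaces in Section 2 is modelled on [KK]. The big divisor in Section 3 follows the idea of Xie's recursive inequalities [X]. Dynamical degrees of maps twisted by a field automorphism are developed in [AX]. I claim no priority for the purely algebraic lemmas, which are proved here in the form needed.

## 2. Characteristics of linear systems

For a tuple $\mathbf g=(g_0,\dots,g_l)$ of nonzero meromorphic functions and $r\ge1$, put

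$$M(r,\mathbf g)=\int_0^{2\pi}\log\max_j|g_j(re^{i\theta})|\,\frac{d\theta}{2\pi},\qquad T(r,\mathbf g)=M(r,\mathbf g)+N(r,\mathbf g).$$

Here $N(r,\mathbf g)$ is the integrated counting function of the signed divisor $\max_j(-\operatorname{ord}_zg_j)$. By Jensen's formula, $T(r,\mathbf g)$ is Cartan's characteristic up to a constant.

A *height* is a function $\tau$ on the nonzero finite-dimensional $\mathbb K$-subspaces of $L$, with values in a partially ordered real vector space, such that

$$\tau(VW)=\tau(V)+\tau(W),\qquad \tau(gV)=\tau(V),\qquad V\subset W\Rightarrow\tau(V)\le\tau(W).\tag{3}$$

Here $g\in L^*$, and $VW$ is the span of all products.

We say that a statement holds for *general* $f$ if it holds for all admissible solutions outside the zero set of some nonzero polynomial over $\mathbb K$. For $g\in L^*$ and general $f$, the function $g(f)$ is defined and nonzero, and $(\sigma g)(f)=\sigma(g(f))$.

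If $\mathbf g$ spans $V$, put $T_V(r)=T(r,\mathbf g(f))$. We regard this as a function of $(f,r)$, modulo functions that are $S(r)$ for general $f$. Then $V\mapsto T_V$ is a well-defined height, for three reasons:

* $T$ is exactly additive when two tuples are replaced by the tuple of their products.
* $T$ is constant for a tuple with one entry, by Jensen's formula.
* If $g_i'=\sum_j a_{ij}g_j$, then $T(r,\mathbf g')\le T(r,\mathbf g)+\sum T(r,a_{ij})+O(1)$.

Let $V_0=\operatorname{span}(1,x_1,\dots,x_q)$, so that $T_{V_0}=T_f$. Every $V$ lies in some $gV_0^m$, and then every height satisfies

$$0\le\tau(V)\le m\,\tau(V_0).\tag{4}$$

Let $X$ be a smooth projective $\mathbb K$-variety with function field $L$. If the rational map defined by $V$ is a morphism on $X$, write $[V]\in\operatorname{Pic}X$ for the pullback of the hyperplane class.

**Lemma 4.** Every height induces a unique homomorphism on $\operatorname{Pic}X$ with $\tau([V])=\tau(V)$. It is nonnegative on effective classes and compatible with pullback by birational morphisms.

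*Proof.* Let $V\subset W=H^0(X,D)$ have no base points. The ring $\bigoplus W^n$ is the homogeneous coordinate ring of the image of $X$ under $|D|$. The linear forms in $V$ have no common zero on that image. By the Nullstellensatz, $VW^n=W^{n+1}$ for large $n$. Hence $\tau(V)=\tau(W)$, so $\tau(V)$ depends only on $[V]$.

Since $[VW]=[V]+[W]$, the resulting function on base-point-free classes is additive. These classes generate $\operatorname{Pic}X$, so it extends uniquely and is compatible with pullback.

If $D$ is effective, choose $A$ with $A$ and $A+D$ very ample. Then $H^0(A)\subset H^0(A+D)$, which gives $\tau(D)\ge0$. ∎

## 3. Proof of Theorem 2

**Lemma 5.** Let $T$ be nondecreasing and unbounded, and let $c>1$ and $\ell>0$. If $T(r+\ell)\ge cT(r)$ outside a set of finite logarithmic measure, then $\liminf r^{-1}\log T(r)\ge\ell^{-1}\log c$.

*Proof.* The exceptional set has linear density zero. If $T(r_0)\ge1$, then
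$$\ell\log T(R+\ell)\ge\int_{r_0}^R\log\frac{T(r+\ell)}{T(r)}\,dr\ge(R-o(R))\log c.\qquad∎$$

We use two known results about nef classes on a projective variety of dimension $q$.

* **Siu's criterion** [La, Theorem 2.2.15]. If $P^q>q\,P^{q-1}\cdot Q$, then $P-Q$ is big. In particular, a positive multiple of it is effective.
* **The reverse Khovanskii–Teissier inequality** [JL, Theorem 3.5]:
$$(A^q)(B_1\cdots B_i\,C_1\cdots C_{q-i})\le\binom qi(B_1\cdots B_i\,A^{q-i})(A^i\,C_1\cdots C_{q-i}).\tag{5}$$

Put $H_j=[\sigma^jV_0]$, on a smooth model carrying the finitely many classes in use. Applying $\sigma$ to the coefficients of a map does not change its degrees. The projection formula therefore gives

$$H_{n+m}^i\cdot H_n^{q-i}=(H_n^q)\,D_i(m).$$

Apply (5) with $A=H_n$. It gives $D_i(m+n)\le\binom qiD_i(m)D_i(n)$, so the limits $\lambda_i$ exist. It also gives

$$H_{2n}^i\cdot H_n\cdot H_0^{q-1-i}\le\binom qi D_i(n)D_{i+1}(n)\qquad(0\le i<q).$$

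Thus $P=H_{2n}+H_0$ satisfies

$$P^q\ge\max_iD_i(2n),\qquad P^{q-1}\cdot H_n\le4^q\max_iD_i(n)D_{i+1}(n).$$

By Siu's criterion, $P-t_nH_n$ is big for

$$t_n=\frac{\max_iD_i(2n)}{2q\,4^q\max_iD_i(n)D_{i+1}(n)}.$$

Note that $t_n^{1/n}\to\rho$. Lemma 4 now gives, for general $f$,

$$t_nT_{\sigma^nf}(r)\le T_f(r)+T_{\sigma^{2n}f}(r)+S(r).\tag{6}$$

For any nonconstant $g\in\mathcal M^q$, the Ahlfors–Shimizu formula reads $T_g(r)=\int_1^rA_g(t)\,dt/t+O(1)$, where $A_g(t)$ is the Fubini–Study area of $g$ on $|z|<t$. Since $A_{\sigma^{\pm n}g}(t)\le A_g(t+n)$, we have

$$T_{\sigma^{\pm n}g}(r)\le2T_g(r+n)+O(1).$$

In particular, $\gamma(\sigma^nf)=\gamma(f)$. Taking $g=\sigma^nf$ in (6), we obtain $t_nT_g(r)\le5T_g(r+n)$ outside a set of finite logarithmic measure.

Since $\gamma\ge0$ always, we may assume $0\le\gamma_0<\log\rho$. Choose $n$ with $n^{-1}\log(t_n/5)>\gamma_0$. Lemma 5 gives $\gamma(f)>\gamma_0$ for general $f$, which is the first assertion.

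For a birational system with $q=2$, we have $\lambda_0=\lambda_2=1$, so $\rho=\lambda_1$. ∎

## 4. The shift is negligible

We need a form of the logarithmic difference lemma of [HK1] in which the radius increases by a fixed amount. Related refinements appear in [HKT, ZK]. For $g\in\mathcal M^*$, put

$$\Delta(r,g)=m(r,\sigma g/g)+m(r,g/\sigma g).$$

This is the mean of $\big|\log|g(z+1)|-\log|g(z)|\big|$ on $|z|=r$. Below, $C$ denotes absolute constants, and $C_g$ denotes constants independent of $r$ and $\ell$.

**Lemma 6.** For $r\ge\ell\ge4$,
$$\Delta(r,g)\le C\,\frac{\log\ell}{\ell}\,\big(T(r+2\ell,g)+C_g\big).$$

*Proof.* Apply the Poisson–Jensen formula in the disc of radius $s=r+\ell$. Its kernels are

$$P(w,\zeta)=\operatorname{Re}\frac{\zeta+w}{\zeta-w},\qquad G(w,a)=\log\left|\frac{s^2-\bar aw}{s(w-a)}\right|,$$

where $|\zeta|=s$ and $a$ runs over the zeros and poles of $g$ in the disc. Let $|z|=r$, and let $w$ lie on the segment $[z,z+1]$.

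*The boundary term.* We have $|\nabla_wP|\le8s/|\zeta-z|^2$. The mean of this bound over $z$ is $8s/(s^2-r^2)\le8/\ell$. So the boundary integral contributes at most $(16/\ell)(T(s,g)+C_g)$.

*One zero or pole.* Fix $a$ and put $\delta=\big||a|-r\big|$. Let $t\in[0,\pi r]$ be the arc length from $z$ to $re^{i\arg a}$. Then $|z-a|\ge\max(\delta,t/\pi)$.

If $t\ge2\ell$, then $|w-a|\ge|z-a|/2$. Using $|s^2-\bar aw|\ge s|w-a|$, we get

$$|\nabla_wG|=\frac{s^2-|a|^2}{|w-a|\,|s^2-\bar aw|}\le\frac{2(s-|a|)}{|w-a|^2}\le C\,\frac{\ell+\delta}{(t+\delta)^2}.$$

The integral of this bound over $t\ge2\ell$ is at most $C$.

On the remaining arc, which has length at most $4\ell$, use

$$|G(z+1,a)-G(z,a)|\le\frac1{\ell-1}+\log\Big(1+\frac1{|z-a|}\Big)+\log\Big(1+\frac1{|z+1-a|}\Big).$$

Each logarithm has arc-length integral at most $2\int_0^{2\ell}\log(1+\pi/t)\,dt\le C\log\ell$. So each zero or pole contributes at most $C(\log\ell)/r$ to the mean.

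*Counting.* Comparing the integrated counting functions at $s$ and $s+\ell$ gives

$$n(s,g)+n(s,1/g)\le C\,\frac r\ell\,\big(T(r+2\ell,g)+C_g\big).\tag{7}$$

Adding the contributions proves the lemma. ∎

Fix a slow solution $f$. The sets
$$G_\ell=\{r\ge1:\ T_f(r+\ell)\le2T_f(r)\}$$
decrease with $\ell$, and by Lemma 5 each has infinite logarithmic measure. So there is an ultrafilter on $[1,\infty)$ containing every $G_\ell$ and the complement of every set of finite logarithmic measure. Write $\langle u\rangle_f$ for the limit of $u(r)/T_f(r)$ along it. Then $\langle S\rangle_f=0$.

**Lemma 7.** For every $g\in\mathbb K(f)^*$, and every tuple $\mathbf g$ of such functions,
$$\langle\Delta(r,g)\rangle_f=0,\qquad\langle T(r,\sigma\mathbf g)\rangle_f=\langle T(r,\mathbf g)\rangle_f.$$

*Proof.* We have $T(r,g)\le C_gT_f(r)$ outside a set of finite logarithmic measure. Translates of that set also have finite logarithmic measure. Hence

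$$\langle T(r+2\ell,g)\rangle_f\le2C_g\quad\text{for every }\ell.\tag{8}$$

Letting $\ell\to\infty$ in Lemma 6 proves the first claim. It also handles the $M$-part of the second, because
$$|M(r,\sigma\mathbf g)-M(r,\mathbf g)|\le\sum_j\Delta(r,g_j).$$

For the $N$-part, let $n(t)$ count the zeros and poles of all the $g_j$. The shift moves each point $a$ of the divisor to $a-1$. This changes its weight $\log^+(r/|a|)$ by at most $2/|a|$ if $2\le|a|\le r+1$, and not at all if $|a|>r+1$. The points with $|a|<2$ contribute $O(1)$. Hence

$$|N(r,\sigma\mathbf g)-N(r,\mathbf g)|\le\frac{2n(r+1)}{r+1}+2\int_2^{r+1}\frac{n(t)}{t^2}\,dt+O(1).$$

By (7) and (8), the first term has normalized limit $O(1/\ell)$. Splitting the integral at $t=\ell$ and using (8) gives the same bound for the second. Let $\ell\to\infty$. ∎

**Proposition 8.** If the slow solutions are dense, there is a real-valued height $h$ with $h(V_0)=1$ and $h(\sigma V)=h(V)$ for all $V$.

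*Proof.* By density, the sets $\{f\text{ slow}:P(f)\neq0\}$, for nonzero polynomials $P$, have the finite intersection property. Choose an ultrafilter containing them, and let $h(V)$ be the limit of $\langle T_V\rangle_f$ along it. The limit is finite by (4). The properties (3) pass to the limit, and Lemma 7 gives invariance. ∎

If $f$ is slow and nondegenerate, we can simply take $h(V)=\langle T_V\rangle_f$.

## 5. Proof of Theorem 1

Now $q=2$, and $\sigma$ is an automorphism of $F=k(x_1,x_2)$. The only input from analysis in this section is the height $h$ of Proposition 8.

### Step 1. Classes on all models

A *model* is a smooth projective surface over $k$ with function field $F$. Let $\mathcal C$ be the direct limit of the groups $\operatorname{Pic}X$ under pullback. It carries the intersection form.

Applying $\sigma$ to the local rings of a model $X$ gives a model $\sigma X$. As a $k$-variety it is $X^\sigma$, and the birational map $X\dashrightarrow\sigma X$ is the system (1). So the equality $\sigma X=X$ of models says that the system is an isomorphism $X\to X^\sigma$.

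The schemes $X$ and $\sigma X$ are always isomorphic over an automorphism of $k$. Hence $\sigma$ acts on $\mathcal C$ and preserves intersection numbers, effectivity and nefness. It sends $K_X$ to $K_{\sigma X}$. With $H=[V_0]$, we have $d_n=\sigma^nH\cdot H$.

Let $E(X)\subset\mathcal C$ be the set of total exceptional classes of all points of $X$, including infinitely near points. There is an orthogonal decomposition

$$\mathcal C=\operatorname{Pic}X\oplus\bigoplus_{e\in E(X)}\mathbb Ze,\qquad e^2=-1.$$

A *cluster* is a subset of $E(X)$ that contains, with each point, all points to which it is infinitely near. Blowing up a finite cluster $Z$ gives a model $Y$ with $E(Y)=E(X)\setminus Z$.

Two models $X,X'$ have a *minimal resolution* $Y$: a model dominating both, with no $(-1)$-curve contracted to both. It satisfies

$$E(Y)=E(X)\cap E(X').\tag{9}$$

The inclusion $\subset$ is clear. A class in the right side but not in $E(Y)$ would be represented on $Y$ by a unique effective divisor, exceptional over both $X$ and $X'$. That divisor contains a $(-1)$-curve, contrary to minimality. In particular, $E(X)\setminus E(X')$ is a finite cluster.

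### Step 2. The invariant functional

Models defined over $\mathbb K$ are cofinal, since we can blow up whole Galois orbits of points. For a class $D$ on such a model, its average $\bar D$ under $\operatorname{Gal}(k/\mathbb K)$ is a rational multiple of a class defined over $\mathbb K$. Using Lemma 4, put $\alpha(D)=h(\bar D)$.

The homomorphism $\alpha:\mathcal C\to\mathbb R$ is nonnegative on effective classes, and $\alpha(H)=1$. It is also $\sigma$-invariant. Indeed, $\sigma$ normalizes the Galois group, so it commutes with averaging. The classes defined over $\mathbb K$ are generated by the $[V]$, and $\sigma[V]=[\sigma V]$.

For each model $X$, define $\alpha_X\in\operatorname{Pic}(X)_{\mathbb R}$ by $\alpha_X\cdot D=\alpha(D)$ for all $D\in\operatorname{Pic}X$. This class is nef. It is nonzero, because for $A$ ample on $X$ some $mA-H$ is effective on a higher model. Invariance gives $\alpha_{\sigma X}=\sigma\alpha_X$.

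If $Y$ is the blow-up of a finite cluster $Z$, then

$$\alpha_Y=\alpha_X-\sum_{e\in Z}\alpha(e)\,e.\tag{10}$$

Since $\alpha_Y^2\ge0$, it follows that

$$\sum_{e\in E(X)}\alpha(e)^2\le\alpha_X^2.\tag{11}$$

By the Hodge index theorem, $\|D\|=\sqrt{-D^2}$ is a seminorm on $\ker\alpha$. It is $\sigma$-invariant, and each $\sigma^{j+1}H-\sigma^jH$ lies in $\ker\alpha$. Therefore

$$2d_n-2=\|\sigma^nH-H\|^2\le n^2\|\sigma H-H\|^2=n^2(2d_1-2).$$

This proves (2).

### Step 3. An invariant class on one model

We first make a blow-up of the kind used in [DF, BD]. Take any model $X$, put $E=E(X)$, and let

$$Z=\Big(\bigcup_{a>0}E\setminus\sigma^{-a}E\Big)\cap\Big(\bigcup_{b>0}E\setminus\sigma^{b}E\Big).$$

By (9), $Z$ is a cluster. It consists of the $e\in E$ whose forward and backward orbits both leave $E$. So it is a union of finite orbit segments, each starting at a different element of the finite set $E\setminus\sigma E$. Hence $Z$ is finite.

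Blow up $Z$, and again write $X$ and $E$ for the result. Now every $e\in E$ has its whole forward orbit or its whole backward orbit in $E$.

Let $e\in E\setminus\sigma E$. Since $\sigma^{-1}e\notin E$, the forward orbit of $e$ lies in $E$ and is infinite. The functional $\alpha$ is constant on this orbit, so (11) forces $\alpha(e)=0$. If $e\in\sigma E\setminus E$, the same argument applies to the backward orbit of $\sigma^{-1}e$, and again $\alpha(e)=0$.

Let $Y$ be the minimal resolution of $X$ and $\sigma X$. By (9) and (10),

$$\alpha_X=\alpha_Y=\alpha_{\sigma X}=\sigma\alpha_X.$$

### Step 4. An integral invariant nef class

The space $W=\{D\in\operatorname{Pic}(X)_{\mathbb R}:\sigma D=D\}$ is defined over $\mathbb Q$ and contains $\alpha_X$.

Suppose $W$ contains a class of positive square. Then it contains an integral one, $A$, and after a change of sign $A$ is big. For large $m$, the complete linear system $|mA|$ has positive dimension and is $\sigma$-invariant. Its moving part, on a model resolving the base points, is a nonzero invariant nef class.

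Otherwise the form is negative semidefinite on $W$. Then $\alpha_X^2=0$, and $\alpha_X$ lies in the radical of $W$. The radical is defined over $\mathbb Q$, and it has dimension at most one by the Hodge index theorem. So a positive multiple of $\alpha_X$ is integral.

In either case there is a nonzero nef class $D\in\mathcal C$ with $\sigma D=D$.

### Step 5. A fibration or a space of initial conditions

Start from a model carrying $D$, and contract $(-1)$-curves orthogonal to $D$ until none remain. The resulting model $X$ still carries $D$.

We use the cone theorem for surfaces [KM, Theorems 1.24 and 1.28]. The closed cone of curves is generated by its $K_X$-nonnegative part and by extremal curves $C$ with $-3\le K_X\cdot C<0$. Each such $C$ is a $(-1)$-curve, a fibre of a $\mathbb P^1$-bundle structure on $X$, or a line in $X=\mathbb P^2$.

**Suppose $D\cdot C=0$ for one of these curves.** Then $C$ must be a fibre, and $D$ is a multiple of its class. So the pencil of fibres is $\sigma$-invariant. Write $F=k(u,v)$, with $u$ a coordinate on the base. Then $\sigma u$ is a Möbius function of $u$ over $k$. Since $F=k(u)(v)=k(u)(\sigma v)$, the element $\sigma v$ is a Möbius function of $v$ over $k(u)$. This is case (L).

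**Otherwise $D\cdot C\ge1$ for all of them.** Then $K_X+3D$ is nef, and so is its image $K_{\sigma X}+3D$. We claim that $\sigma X=X$.

Let $Y$ be the minimal resolution of $X$ and $\sigma X$. If $Y\ne X$, some $(-1)$-curve $C\subset Y$ is contracted to $X$ but not to $\sigma X$. Then $D\cdot C=0$. Write $K_Y=K_{\sigma X}+R$, with $R$ effective and exceptional over $\sigma X$. Since $C$ is not a component of $R$,

$$(K_{\sigma X}+3D)\cdot C=-1-R\cdot C<0.$$

This contradicts nefness, so $Y=X$. By symmetry $Y=\sigma X$, which proves the claim.

### Step 6. The action on the Picard group

We now have $\sigma X=X$.

**Suppose some $\sigma^m$, $m\ge1$, acts trivially on $\operatorname{Pic}X$.** The rational surface $X$ dominates $\mathbb P^2$ or a Hirzebruch surface. In the first case $\sigma^m$ preserves the net of lines, so it is projectively linear. In the second it preserves the pencil of fibres, and we argue as in Step 5. This is case (L).

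**Suppose the action has infinite order.** The stabilizer of an integral class of positive square in the isometry group of $\operatorname{Pic}X$ is finite, by the Hodge index theorem. Fixed subspaces are defined over $\mathbb Q$, so for every $m\ge1$,

$$B^2\le0\quad\text{for all }B\in\operatorname{Pic}(X)_{\mathbb R}\text{ with }\sigma^mB=B.\tag{12}$$

In particular $D^2=0$. Applying (12) to $K_X+tD$ for all real $t$ gives $K_X\cdot D=0$ and $K_X^2\le0$. On the other hand, $K_X+3D$ is nef, so
$$K_X^2=(K_X+3D)^2\ge0.$$
Thus $K_X^2=0$, and by the Hodge index theorem $K_X$ is proportional to $D$.

The canonical class of a rational surface is not nef, so $-K_X$ is nef. Riemann–Roch gives $h^0(-K_X)\ge1+K_X^2=1$. As $-K_X$ is nef of square zero, every component of an effective anticanonical divisor is orthogonal to it. This is case (P).

### Step 7. Degree growth

A fixed birational change of variables over $k$ changes the degrees by a bounded factor. In case (L), either $\sigma^{mn}$ is projectively linear, or its action on $v$ is a product of $n$ matrices of bounded degree in $u$. Since $d_{a+b}\le d_ad_b$, we get $d_n=O(n)$.

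In case (P), $\sigma$ preserves a lattice in the negative definite space $K_X^\perp/\mathbb RK_X$. So some power $\psi=\sigma^m$ acts trivially on that space. Let $A$ be ample and put $a=\psi A-A\in K_X^\perp$. Then $\psi a=a+cK_X$ for some $c$, and

$$\psi^nA=A+na+\binom n2c\,K_X.$$

If $c=0$, the identities $(\psi^nA)^2=A^2$ give $a^2=a\cdot A=0$. Then $a=0$, contrary to (12). Hence $\psi^nA\cdot A\asymp n^2$.

Each of the nef and big classes $A,H$ is bounded by a multiple of the other, so $d_{mn}\asymp n^2$. Submultiplicativity gives $d_n\asymp n^2$. The two cases are therefore exclusive. ∎

## 6. Proof of Theorem 3

Take $h(V)=\langle T_V\rangle_f$, identify $L$ with $\mathbb K(f)$, and let $X$ be the surface in (P).

The classes $\alpha_X$ and $-K_X$ are nef and invariant. By (12), applied to them and to their sum, $\alpha_X^2=\alpha_X\cdot K_X=0$. So $\alpha_X=-cK_X$ with $c>0$. By (11), $\alpha$ vanishes on $E(X)$. Hence

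$$\alpha(B)=-c\,K_X\cdot B\qquad(B\in\mathcal C).\tag{13}$$

If $C$ is a $\sigma$-periodic curve on $X$, then (12), applied to $C+tK_X$ for all $t$, gives $\alpha(C)=0$.

Fix $u\in L^*$. Let $Z_n$ be the common zero divisor of $u,\sigma u,\dots,\sigma^nu$ on $X$. Take $n$ at least the number of components of $Z_0$. If $C$ is a component of $Z_n$, then $C,\sigma^{-1}C,\dots,\sigma^{-n}C$ are all components of $Z_0$, so $C$ is periodic. Thus $\alpha(Z_n)=0$.

Let $U$ be the $\mathbb K$-span of $u,\dots,\sigma^nu$. The class $[\mathbb K+U]-[U]$ pushes forward to $Z_n$ on $X$. By (13), $h(\mathbb K+U)=h(U)$.

Adjoining $1$ to a tuple does not decrease its counting function. Therefore, up to $S(r)$,

$$T_{\mathbb K+U}(r)-T_U(r)\ge\int_0^{2\pi}\log^+\frac1{\max_j|\sigma^ju|}\,\frac{d\theta}{2\pi}\ge m(r,1/u)-\sum_{j=1}^nm(r,\sigma^ju/u).$$

By Lemma 7 the last sum has normalized limit zero. Hence $\langle m(r,1/u)\rangle_f=0$ for every $u\in L^*$.

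Finally, let $B=[\operatorname{span}(1,x_i)]$, on a model $Y$ dominating $X$. It is the class of a fibration with rational fibres, so $K_Y\cdot B=-2$. Since $K_Y-K_X$ is effective, (13) gives $\langle T(r,f_i)\rangle_f\ge2c>0$. Taking $u=f_i-a$ and $u=1/f_i$ proves that the deficiencies vanish.

A nonconstant entire function has deficiency one at infinity, so the last assertion follows from Theorem 1. ∎

## 7. An arithmetic version

Halburd's Diophantine integrability test replaces the characteristic by the logarithmic Weil height $\operatorname{ht}$. For nonautonomous equations it has been justified in particular families; see [AH, HK3]. Section 5 works over any field of characteristic zero with an automorphism, and gives the following general statement.

**Theorem 9.** Let $\Phi$ be a birational map of the plane over $\mathbb Q(z)$. Let $(x_n,y_n)\in\mathbb Q^2$ satisfy $(x_{n+1},y_{n+1})=\Phi(n;x_n,y_n)$ for $n\ge n_0$. Assume that no nonzero polynomial over $\mathbb Q$ vanishes at infinitely many of the points $p_n=(n,x_n,y_n)$. Put
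$$B(N)=\sum_{n=n_0}^N\operatorname{ht}(1:x_n:y_n).$$
If $N\log N=o(B(N))$ and $\liminf N^{-1}\log B(N)=0$, then the conclusions of Theorem 1 hold with $\mathbb K=\mathbb Q(z)$.

*Proof.* For a tuple $\mathbf g$ of nonzero elements spanning $V$, put $B_V(N)=\sum_{n\le N}\operatorname{ht}(\mathbf g(p_n))$, omitting the finitely many undefined terms. These sums satisfy (3) up to $O(N\log N)$.

Since $(\sigma\mathbf g)(p_n)=\mathbf g(p_{n+1})$ for large $n$,
$$|B_{\sigma V}(N)-B_V(N)|\le C_V\big(B(N+1)-B(N)\big)+O(N\log N).$$

The growth hypothesis gives a sequence of $N$ along which $B(N+1)/B(N)\to1$. An ultrafilter limit of $B_V(N)/B(N)$ along that sequence is an invariant real height with $h(V_0)=1$. Apply Section 5. ∎
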